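\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bR}{\overline{\mathcal{R}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\setlist[enumerate]{label=(\roman*),itemsep=0mm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
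\newtheorem{quest}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\title{Canonical measures in \'etale towers of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We decide whether Kazhdan's theorem on the convergence of canonical measures holds for \'etale towers of Berkovich curves in characteristic zero, a problem raised by Shokrieh--Wu. It holds when the residue characteristic is zero, and it fails for every $p$-adic curve of genus at least two. Canonical measures do converge along the congruence tower of every $\ell$-adic or $p$-adic local system. The main step is an asymptotically exact formula for the different of a $p$-adic congruence tower in terms of its geometric Sen operator. For the pro-$p$ homology tower, the limit is the expected zero divisor of a random Hodge--Tate form. We also show that $p$-adic curves carry no probability measure that is functorial for finite \'etale maps.
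\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

A compact Riemann surface of genus at least two has a canonical measure, obtained from its holomorphic $1$-forms, and a hyperbolic measure, obtained from uniformization. Kazhdan \cite{Kaz75} proved that the first determines the second: along any tower of finite Galois covers converging to the universal cover, the canonical measures converge to the hyperbolic measure. Baik--Shokrieh--Wu \cite{BSW20} showed that convergence holds along arbitrary Galois towers.

On a Berkovich curve, the canonical measure is Zhang's admissible measure \cite{Zha93}. It records where the genus of the stable reduction is located, and it is the limit of complex canonical measures in degenerating families \cite{Shi20}. Shokrieh and Wu \cite{SW19} proved Kazhdan's theorem for topological covers of the skeleton. In \cite[\S1.3]{SW19} they proposed extending it to unramified harmonic covers and to the covers coming from the tempered fundamental group. The finite covers of the latter kind are all the finite \'etale covers. They can be wildly ramified, and then their skeleta are not governed by the skeleton of the base. We solve this problem over fields of characteristic zero.

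Let $C$ be a complete algebraically closed nonarchimedean field of characteristic $0$, and let $X$ be a smooth projective curve of genus $g\geq 2$ over $C$, viewed as a Berkovich space. By a \emph{cover} we mean a connected finite \'etale Galois cover $\pi\colon Y\to X$. We write $\mu_Y$ for Zhang's probability measure on $Y$ and put
\[
\nu_Y:=\pi_*\mu_Y .
\]
A \emph{tower} is a sequence of covers $X_n\to X$, each dominating the preceding one. It is \emph{cofinal} if every cover is dominated by some $X_n$. In residue characteristic $p$, the Hodge--Tate map attaches a regular $1$-form $\omega_\xi$ to each $\xi\in H^1(X,\Zp)$.

\begin{thmx}[Theorems \ref{thm-zero} and \ref{thm-cofinal}]\label{thm-A}
The measures $\nu_{X_n}$ converge weakly along every cofinal tower if and only if $C$ has residue characteristic $0$. More precisely:
\begin{enumerate}
\item In residue characteristic $0$, they converge along every tower. Along cofinal towers the limit is $K_\Sigma/(2g-2)$, where $K_\Sigma$ is the canonical divisor of the minimal skeleton $\Sigma$ of $X$.
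\item In residue characteristic $p$, the measure $\dv(\omega_\xi)/(2g-2)$ is the limit along some cofinal tower whenever $\omega_\xi\neq0$. There are uncountably many such limits, and one cofinal tower accumulates at all of them.
\end{enumerate}
\end{thmx}

Part (ii) is deduced from a convergence theorem, which we now describe. Assume that the residue characteristic is $p$, with $v(p)=1$. When a cover $Y$ is very ramified, $\nu_Y$ is determined up to a small error by the Laplacian of the different function $\delta_Y$. To find a limit, one therefore needs the different up to $o(1)$.

Let $\LL$ be a $\Zp$-local system on $X$. Its \emph{congruence tower} consists of the smallest covers $X_n$ that trivialize $\LL/p^n$. Let $\theta$ be the geometric Sen operator of $\LL$ \cite{Pan22,RC26}, a $1$-form with values in $\End(\LL)\otimes\widehat{\OO}_X$. For a point $x\in X$ of type 2, let $a$ be a geometric point over $x$, and let $t$ be a rational function that reduces to a separating variable on the residue curve at $x$. Define
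\[
\Phi(x):=\int_{\End(\LL_a)}v\Big(\frac{\tr(A\theta_a)}{dt}\Big)\,dA,
\]
where $dA$ is the Haar probability measure.

\begin{thmx}[Theorems \ref{thm-different} and \ref{thm-senzero}]\label{thm-B}
If $\theta\neq0$, then $\Phi(x)$ is finite at every point $x$ of type 2, and
\[
\delta_{X_n}(x)=n+\frac1{p-1}-\Phi(x)+O(np^{-n/20}).
\]
If $\theta=0$, then $\delta_{X_n}$ is independent of $n$ for $n\geq15$.
\end{thmx}

To prove this, we write $\delta_{X_n}(x)$ as an integral involving the monodromy groups of the discs centred at $a$. Only discs of radius close to $|p|^n$ affect the constant term. On these the monodromy modulo $p^n$ is abelian, and each of its characters is the Kummer character of the exponential of a linear function. The Sen operator supplies the slope of that function. Taking Laplacians gives the next theorem.

\begin{thmx}[Theorem \ref{thm-congruence} and Corollary \ref{cor-abelian}]\label{thm-C}
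For every prime $\ell$ and every $\Z_\ell$-local system on $X$, the measures $\nu_{X_n}$ converge along the congruence tower. If $\ell=p$ and $\theta\neq0$, the limit $\nu$ satisfies
\[
(2g-2)\int f\,d\nu=\int f\,dK_\Sigma-\int\Phi\,\Delta f
\]
for every test function $f$ carried by a skeleton $\Sigma$ (see \S\ref{sec-skeleta}). For the covers with groups $H_1(X,\Z/p^n)$, the limit is
\[
\frac1{2g-2}\int_{H^1(X,\Zp)}\dv(\omega_\xi)\,d\xi .
\]
\end{thmx}

Adding a local system with finite monodromy to $\LL$ does not change $\Phi$. Thus any cover can be refined so that its measure is close to $\nu$, which leads to Theorem \ref{thm-A}(ii).

One might still hope to define a $p$-adic hyperbolic measure in another way. Using the Hodge--Tate period map of a Shimura curve, we show that no definition is compatible with \'etale maps.

\begin{thmx}[Theorem \ref{thm-functorial}]\label{thm-D}
One can attach a probability measure $m_X$ to every curve $X/C$ of genus $\geq2$, with $\pi_*m_Y=m_X$ for all finite \'etale maps $\pi\colon Y\to X$, if and only if $C$ has residue characteristic $0$.
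\end{thmx}

\begin{rem*}[Related Work]
The closest precursor of Theorem \ref{thm-C} is due to Lepage \cite{Lep13,Lep23}. He showed that the stable reductions in the $\Zp$-tower of a class $\xi$ acquire new components near each zero of $\omega_\xi$ whose order is not of the form $p^k-1$. For odd $p$ and simple zeros, the limit along this one tower should also be obtainable from his computation by counting genera. Theorem \ref{thm-C} allows arbitrary zeros and non-abelian monodromy.

Theorem \ref{thm-B} is a geometric counterpart, with an exact constant term, of Sen's ramification theorem \cite{Sen72}, from which we take the idea of using abelian subquotients. For relations between Sen operators and inertia over discretely valued fields, see He \cite{He22}. The different function and its Riemann--Hurwitz formula are due to Cohen--Temkin--Trushin \cite{CTT16}, and the description of higher ramification by discs is due to Temkin \cite{Tem17}. We reprove the forms of these results that we need. The use of L\"uck approximation in \S\ref{sec-tame} follows \cite{SW19,BSW20}.
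\end{rem*}

\subsection*{Outline of the article}
\S\ref{sec-measures} compares $\nu_Y$ with the Laplacian of the different.

\S\ref{sec-discs} computes the different on a generic disc and bounds the error in this comparison.

\S\ref{sec-tame} treats towers with no wild ramification, including all towers in residue characteristic $0$.

\S\ref{sec-sen} linearizes a $\Zp$-local system on small discs and proves Theorem \ref{thm-B}.

\S\ref{sec-limits} deduces the results on congruence towers, cofinal towers and functorial measures.

\subsection*{Notation and conventions}
The valuation $v$ of $C$ is additive, real-valued and nontrivial. In residue characteristic $p$ we take $v(p)=1$ and fix an isomorphism $\Zp(1)\cong\Zp$. Curves are connected, smooth and projective, and local systems are free of finite rank. Measures are Radon measures, and convergence is weak convergence. We write $[x]$ for the Dirac mass at $x$ and regard divisors as measures. If $D$ is an open unit disc with coordinate $T$ and $u>0$, then $D(u)$ is the closed disc $\{v(T)\geq u\}$.

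\section{Canonical measures and the different}\label{sec-measures}
In this section, the residue characteristic is arbitrary. After recalling Zhang's measure, we estimate $\nu_Y$ in terms of the different of $Y\to X$.

\subsection{Skeleta and Zhang's measure}\label{sec-skeleta}
Our reference for skeleta is \cite{BPR13}. A \emph{skeleton} $\Sigma\subset X$ is the dual graph of a semistable model. Its vertices are points of type 2, and $g(x)$ denotes the genus of the residue curve at such a point. An edge $e$ corresponds to an annulus $\{0<v(T)<l(e)\}$ and has length $l(e)$. There are retractions $\tau_\Sigma\colon X\to\Sigma$, and they identify $X$ with the inverse limit of its skeleta. The canonical divisor
\[
K_\Sigma:=\sum_x\big(2g(x)-2+\val(x)\big)[x]
\]
satisfies $\tau_{\Sigma*}K_{\Sigma_1}=K_\Sigma$ for $\Sigma\subset\Sigma_1$.

For a continuous piecewise $C^2$ function $f$ on $\Sigma$, put $\Delta f=f''dx+\sum_xs_x(f)[x]$, where $s_x(f)$ is the sum of the outgoing slopes at $x$. Thus $\int f_1\Delta f_2=-\int f_1'f_2'\,dx$. A \emph{test function carried by $\Sigma$} is a continuous function on $\Sigma$ that is affine on each edge, extended to $X$ by $\tau_\Sigma$. Its Laplacian is the same on every larger skeleton. Test functions are dense among the continuous functions on $X$.

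Regard $\Sigma$ as an electrical network. Let $R_e\in[0,\infty]$ be the resistance between the ends of $e$ in $\Sigma\smallsetminus e$, and let $\lambda_e$ be the uniform probability measure on $e$. Zhang's measure is defined by
\[
g\,\mu_X=\sum_xg(x)[x]+\sum_eF(e)\lambda_e,\qquad F(e):=\frac{l(e)}{l(e)+R_e},
\]
and does not depend on $\Sigma$. For $y\in\Sigma$, let $r_y(x)$ be the resistance between $x$ and $y$. This function is $1$-Lipschitz. By a theorem of Chinburg--Rumely \cite{CR93} (see \cite[\S14]{BR07}),
\begin{equation}\label{eq-CR}
2g\,\mu_X-K_\Sigma=\sum_x(2-\val(x))[x]+2\sum_eF(e)\lambda_e=2[y]-\Delta r_y .
\end{equation}

\subsection{The different function}
Let $x\in X$ be of type 2. A \emph{parameter} at $x$ is a rational function $t$ with $v(t(x))=0$ whose reduction is a separating variable on the residue curve. For a rational form $\omega=h\,dt$, the number $v_x(\omega):=v(h(x))$ does not depend on $t$. It is the valuation of $\omega$ in the dualizing sheaf of any semistable model with vertex $x$. For $\omega\neq0$, the slope formula \cite[\S2]{KRZB16} says that $x\mapsto v_x(\omega)$ extends to a continuous piecewise affine function $v(\omega)$ on any skeleton $\Sigma$, and that
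\begin{equation}\label{eq-slope}
\Delta v(\omega)=K_\Sigma-\tau_{\Sigma*}\dv(\omega).
\end{equation}

Let $\pi\colon Y\to X$ be a cover of degree $N$. Its \emph{different} at $x$ is
\[
\delta_Y(x):=v_y(\pi^*\omega)-v_x(\omega),\qquad y\in\pi^{-1}(x).
\]
This is independent of $y$ and $\omega$, and it is additive under composition of covers.

Call $\Sigma$ \emph{adapted} to $Y$ if $\Sigma':=\pi^{-1}(\Sigma)$ is a skeleton of $Y$ whose vertices are the preimages of the vertices of $\Sigma$. We use the following facts from \cite[\S\S4--5]{ABBR15}. Every skeleton is contained in an adapted one. For adapted $\Sigma$, the map $\pi$ commutes with the retractions and extends to a finite morphism of the semistable models. It dilates each edge of $\Sigma'$ by its degree on that edge, which is the order of the stabilizer of the edge.

\begin{lem}\label{lem-RH}
If $\Sigma$ is adapted to $Y$, then $\delta_Y$ extends to a piecewise affine function on $\Sigma$, and
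\[
\pi_*K_{\Sigma'}=N(K_\Sigma+\Delta\delta_Y).
\]
\end{lem}
\begin{proof}
The function $v(\pi^*\omega)$ is Galois invariant. It therefore descends to a piecewise affine function on $\Sigma$, which equals $v(\omega)+\delta_Y$. The dilation factors over each edge add up to $N$, so $\pi_*\Delta(f\circ\pi)=N\Delta f$ for piecewise affine $f$. Since $\pi$ is \'etale, $\pi_*\dv(\pi^*\omega)=N\dv(\omega)$. Now push forward \eqref{eq-slope} for $\pi^*\omega$ and subtract $N$ times \eqref{eq-slope} for $\omega$.
\end{proof}

For any skeleton $\Sigma$, let $h_Y(\Sigma)$ be the smallest order of the stabilizer of a type 2 point of $Y$ lying over $\Sigma$.

\begin{prop}\label{prop-estimate}
For every test function $f$ carried by $\Sigma$ and every cover $Y$,
\[
\Big|(2g-2)\int f\,d\nu_Y-\int f\,dK_\Sigma-\int\delta_Y\,\Delta f\Big|\leq\frac{4\|f\|_\infty+\int_\Sigma|f'|\,dx}{h_Y(\Sigma)}.
\]
\end{prop}
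\begin{proof}
Choose an adapted skeleton $\Sigma_1\supset\Sigma$ and a point $y\in\Sigma_1'$. Integrate $f\circ\pi$ against \eqref{eq-CR} for $Y$. By Lemma \ref{lem-RH} and $2g(Y)=N(2g-2)+2$, the expression inside the absolute value equals
\[
\frac2N\Big(f(\pi(y))-\int f\,d\nu_Y\Big)+\frac1N\int_{\Sigma_1'}(f\circ\pi)'\,r_y'\,dx .
\]
The first term is at most $4\|f\|_\infty/N$ in absolute value, and $N\geq h_Y(\Sigma)$. In the second term, $|r_y'|\leq1$, and only edges over $\Sigma$ contribute. An edge $e\subset\Sigma$ of $\Sigma_1$ has at most $N/h_Y(\Sigma)$ edges above it. On each of them, $f\circ\pi$ has the same total variation as $f$ has on $e$.
\end{proof}

\begin{cor}\label{cor-Harnack}
For every skeleton $\Sigma$ there is a constant $c$ such that $|\delta_Y(x)-\delta_Y(x')|\leq c$ for all covers $Y$ and all points $x,x'\in\Sigma$ of type 2.
\end{cor}
\begin{proof}
Subdivide $\Sigma$ at $x$ and $x'$, and solve $\Delta f=[x]-[x']$ with $f(x)=0$. Then $f$ is the potential of a unit current, so $|f'|\leq1$. Hence $\|f\|_\infty$ and $\int|f'|\,dx$ are at most the total length of $\Sigma$. Apply Proposition \ref{prop-estimate}, using $h_Y(\Sigma)\geq1$.
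\end{proof}

\section{Ramification on generic discs}\label{sec-discs}
In this section, we express the different through the monodromy of a cover on concentric discs. As a consequence, the error in Proposition \ref{prop-estimate} is exponentially small in the different.

\subsection{Covers of a disc by a disc}
Let $C'/C$ be a complete algebraically closed extension. Let $E\to D$ be a finite \'etale Galois morphism of open unit discs over $C'$, with group $I$. Choose coordinates $S$ on $E$ and $T$ on $D$ so that $0$ maps to $0$. For $\sigma\in I$ put $i(\sigma)=v(S(\sigma0))$, so that $i(1)=\infty$. Let $I(u)\subset I$ be the stabilizer of the connected component through $0$ of the preimage of $D(u)$. This is the monodromy group of the cover on $D(u)$. The \emph{different} and the \emph{break} are
\[
d(E/D):=v\Big(\frac{dT}{dS}(0)\Big),\qquad\beta(E/D):=\sup\{u:I(u)\neq1\},
\]
with $\beta(E/D)=0$ if $I=1$.

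\begin{lem}\label{lem-disc}
Write $d=d(E/D)$ and $\beta=\beta(E/D)$.
\begin{enumerate}
\item If $u=\sum_{\sigma\in I}\min(w,i(\sigma))$ with $w>0$, then the component through $0$ over $D(u)$ is $E(w)$, and $I(u)=\{\sigma:i(\sigma)\geq w\}$.
\item The series $dT/dS$ is a constant times a unit of $\OO_{C'}[[S]]$, and
\[
d=\sum_{\sigma\neq1}i(\sigma)=\int_0^\infty\Big(1-\frac1{|I(u)|}\Big)du\leq\min\big(\beta,v(|I|)\big).
\]
\item For $u>\beta$, the map $E(u-d)\to D(u)$ is an isomorphism.
\end{enumerate}
\end{lem}
\begin{proof}
Write $T=\sum c_kS^k$ with $c_k\in\OO_{C'}$. The map is finite of degree $|I|$, so $c_{|I|}$ is the first coefficient that is a unit. The zeros of $T$ are simple and form the orbit of $0$. By Weierstrass preparation,
\begin{equation}\label{eq-product}
T=\varepsilon\prod_{\sigma\in I}\big(S-S(\sigma0)\big),\qquad\varepsilon\in\OO_{C'}[[S]]^\times .
\end{equation}
Thus $E(w)$ maps onto $D(u)$, and the preimage of $D(u)$ is the union of the discs $\sigma E(w)$. These all have the same radius, so any two are equal or disjoint. This proves (i).

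Differentiating \eqref{eq-product} at $0$ gives $d=\sum_{\sigma\neq1}i(\sigma)$. By (i) we have $du=|I(u)|\,dw$ away from finitely many points, so the integral equals $\int_0^\infty\#\{\sigma\neq1:i(\sigma)\geq w\}\,dw=d$. In particular $d\leq\beta$. The series $dT/dS$ has no zero on $E$, so $v(kc_k)\geq v(c_1)=d$ for all $k$. This gives the first assertion of (ii), and $k=|I|$ gives $d\leq v(|I|)$. Finally, if $I(u)=1$, then $u=w+d$ in (i), which proves (iii).
\end{proof}

The next lemma is a weak form of an inequality of Hyodo \cite{Hyo87}. It is needed only for Theorem \ref{thm-senzero}.

\begin{lem}\label{lem-Hyodo}
Assume that the residue characteristic is $p$. Let $E\to E'\to D$ be finite \'etale morphisms of open unit discs, each of degree $p$, whose composite is Galois and cyclic. If $\beta(E/D)<1/2$, then $\beta(E/D)\geq2\beta(E'/D)$.
\end{lem}
\begin{proof}
Let $\sigma$ generate $I$, and put $i_1=i(\sigma)$ and $i_2=i(\sigma^p)$. By Lemma \ref{lem-disc} and the chain rule,
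\begin{align*}
\beta(E'/D)&=p^2i_1, & \beta(E/D)&=(p^2-p)i_1+pi_2,\\
d(E'/D)&=(p^2-p)i_1, & d(E/E')&=(p-1)i_2.
\end{align*}
Let $\cA_0\subset\cA_1\subset\cA_2$ be the rings of power series over $\OO_{C'}$ on $D$, $E'$ and $E$. Each is finite free and monogenic over the preceding one. By Lemma \ref{lem-disc}(ii), the two different ideals are generated by constants $\varpi_1$ and $\varpi_2$, of valuations $d(E'/D)$ and $d(E/E')$. Hence the trace $\Tr_j\colon\cA_j\to\cA_{j-1}$ has image $\varpi_j\cA_{j-1}$.

Put $\nabla=\sigma-1$. Modulo $p$ we have
\[
\sigma^p-1\equiv\nabla^p,\qquad\Tr_2\equiv\nabla^{p(p-1)},\qquad1+\sigma+\dots+\sigma^{p-1}\equiv\nabla^{p-1}.
\]
Choose $z\in\cA_2$ with $\Tr_2z=\varpi_2$, and let $y=\nabla^{(p-1)^2}z$. Then $\nabla^{p-1}y\equiv\varpi_2$ and $(\sigma^p-1)y\equiv\nabla\varpi_2=0$ modulo $p$. Consequently $y_1:=\Tr_2(zy)/\varpi_2\in\cA_1$ satisfies
\[
y_1\equiv y,\qquad\Tr_1y_1\equiv\varpi_2\pmod{(p/\varpi_2)\cA_2}.
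\]
As $v(\varpi_2)\leq\beta(E/D)<1/2$, the Gauss valuation of $\Tr_1y_1$ is exactly $v(\varpi_2)$.

Since $\sigma$ has no fixed point, $\nabla S$ has no zero. It is therefore divisible by a constant of valuation $i_1$, and so is all of $\nabla\cA_2$. Hence $y$ and $y_1$ have Gauss valuation at least $(p-1)^2i_1$. We conclude that $v(\varpi_2)\geq v(\varpi_1)+(p-1)^2i_1$, that is, $i_2\geq(2p-1)i_1$. Thus $\beta(E/D)\geq(3p^2-2p)i_1\geq2p^2i_1$.
\end{proof}

\subsection{Generic discs}\label{sec-generic}
Let $x\in X$ be of type 2, with parameter $t$. Let $C'$ be a completed algebraic closure of $\cH(x)$, and let $a\in X(C')$ be the tautological point. Take a semistable model with vertex $x$ and extend its scalars to $\OO_{C'}$. The reduction of $a$ lies over the generic point of the component of $x$. So the model is smooth there, and $t$ is an \'etale coordinate. The residue class $D_a\subset X_{C'}$ of $a$ is thus an open unit disc with coordinate $T=t-t(a)$. It does not depend on the model. We call it the \emph{generic disc} at $x$.

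\begin{prop}\label{prop-generic}
Let $Y$ be a cover, let $a'\in Y(C')$ lift $a$, and let $y\in Y$ be the image of $a'$. Then $D_{a'}$ is a connected component of the preimage of $D_a$, and $\delta_Y(x)=d(D_{a'}/D_a)$. The Galois group of $D_{a'}\to D_a$ fixes $y$.
\end{prop}
\begin{proof}
Use an adapted skeleton with vertex $x$. The morphism of models is finite, so the preimage of a residue class is a finite disjoint union of residue classes. This gives the first claim. If $s$ is a parameter at $y$, then both differents equal $v((dt/ds)(y))$. An automorphism that preserves $D_{a'}$ fixes the reduction of $a'$. It therefore preserves the unique component through that point, and so it fixes $y$.
\end{proof}

\begin{cor}\label{cor-wild}
Assume that the residue characteristic is $p$. Fix a point $x_0$ of type 2 and a test function $f$ carried by $\Sigma$. Uniformly in the cover $Y$,
\[
(2g-2)\int f\,d\nu_Y=\int f\,dK_\Sigma+\int\delta_Y\,\Delta f+O\big(p^{-\delta_Y(x_0)}\big).
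\]
\end{cor}
\begin{proof}
By Proposition \ref{prop-generic} and Lemma \ref{lem-disc}(ii), the stabilizer of a point over a type 2 point $x$ has order at least $p^{\delta_Y(x)}$. Corollary \ref{cor-Harnack}, for a skeleton containing $\Sigma$ and $x_0$, then gives $h_Y(\Sigma)\geq p^{\delta_Y(x_0)-c}$. Now apply Proposition \ref{prop-estimate}.
\end{proof}

\section{Tame towers}\label{sec-tame}
In this section, we prove convergence in the absence of wild ramification. Call a cover $Y$ \emph{tame} if $\delta_Y=0$. By Proposition \ref{prop-generic} and Lemma \ref{lem-disc}(ii), a cover is tame whenever its degree is invertible in the residue field.

\begin{lem}\label{lem-tame}
If $Y$ is tame, then every skeleton $\Sigma$ of $X$ is adapted to $Y$.
\end{lem}
\begin{proof}
Start with an adapted $\Sigma_1\supset\Sigma$. One obtains $\Sigma$ from $\Sigma_1$ by repeatedly removing a leaf of genus $0$ or erasing a vertex of genus $0$ between two edges, and these operations take skeleta to skeleta \cite[\S\S3--4]{BPR13}. Let $x$ be the vertex to be removed, and let $y$ lie over $x$ with stabilizer of order $h$. Lemma \ref{lem-RH} gives
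\[
2g(y)-2+\val(y)=h\,(\val(x)-2).
\]
Since $\val(y)\geq\val(x)$ and $\val(x)\in\{1,2\}$, this forces $g(y)=0$ and $\val(y)=\val(x)$. The same operation can therefore be performed at all points over $x$, and the smaller skeleton is again adapted.
\end{proof}

\begin{prop}\label{prop-tame}
Let $(X_n)$ be a tower. Suppose that for some $m$, all the covers $X_n\to X_m$ with $n\geq m$ are tame. Then $\nu_{X_n}$ converges.
\end{prop}
\begin{proof}
We may replace $X$ by $X_m$ and assume that the degrees $N_n$ tend to infinity. Put $H_n=\Gal(X_n/X)$ and $G=\varprojlim H_n$. Fix a skeleton $\Sigma$ with oriented edges, and let $\Sigma_n\subset X_n$ be its preimage. For each vertex or edge $c$ of $\Sigma$, choose compatible lifts $c_n$. Their stabilizers $H_{n,c}$ are the images of a closed subgroup $G_c\subset G$. By Lemmas \ref{lem-tame} and \ref{lem-RH} and the first equality in \eqref{eq-CR},
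\begin{equation}\label{eq-tame}
\frac{2g(X_n)}{N_n}\,\nu_{X_n}=K_\Sigma+\sum_x\frac{2[x]}{|H_{n,x}|}-\sum_e\frac{[e^+]+[e^-]}{|H_{n,e}|}+2\sum_eF_n(e)\lambda_e .
\end{equation}
Here $e^\pm$ are the ends of $e$, and $F_n(e)=N_n^{-1}\sum_{e'\mapsto e}F(e')\leq1/|H_{n,e}|$. The orders $|H_{n,c}|$ are nondecreasing in $n$. So it remains to show that $F_n(e)$ converges for $e$ in the set $\mathcal{E}$ of edges with $G_e$ finite.

Give the real $1$-chains of $\Sigma_n$ the inner product in which the edges are orthogonal and $\|e'\|^2=l(e')$. Let $Z_n$ be the space of cycles. By Thomson's principle, $F(e')$ is the diagonal entry at $e'$ of the orthogonal projection $P_{Z_n}$. Hence $N_nF_n(e)=\tr(P_eP_{Z_n})$, where $P_e$ projects to the chains over $e$. Let $Z_n'$ consist of the chains supported over $\mathcal{E}$ whose boundary vanishes over every vertex $x$ with $G_x$ finite. A cell $c$ with $G_c$ infinite has $o(N_n)$ lifts. Thus $Z_n\cap Z_n'$ has codimension $o(N_n)$ in both $Z_n$ and $Z_n'$, and
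\[
F_n(e)=N_n^{-1}\tr(P_eP_{Z_n'})+o(1).
\]

For large $n$, the finite groups $G_c$ embed in $H_n$. A chain over $e\in\mathcal{E}$ is then uniquely of the form $z_e\cdot e_n$, with $z_e\in\R[H_n]$ right invariant under $G_e$. Its squared norm is $l(e)\|z_e\|^2$. Choose $\gamma_e^\pm\in G$ with $(e_n)^\pm=\gamma_e^\pm\cdot(e^\pm)_n$ for all $n$. The boundary condition over $x$ reads
\[
\Big(\sum_{e^+=x}z_e\gamma_e^+-\sum_{e^-=x}z_e\gamma_e^-\Big)\sum_{\gamma\in G_x}\gamma=0 .
\]
Hence $Z_n'=\{z\in\R[H_n]^{\mathcal{E}}:zM=0\}$, where $M$ is a matrix over $\Z[\Gamma]$ independent of $n$, and $\Gamma\subset G$ is a finitely generated abstract subgroup.

Put $M_1=\diag(l(e)^{-1/2})M$ and $Q=M_1M_1^*$. Let $s_{n,e}$ and $s_e$ be the spectral measures of $Q$ at the $e$-th basis vector of $\R[H_n]^{\mathcal{E}}$ and of $\ell^2(\Gamma)^{\mathcal{E}}$, respectively. Since $Q$ commutes with left translations, $N_n^{-1}\tr(P_eP_{Z_n'})=s_{n,e}(\{0\})$. The supports of these measures are uniformly bounded, and each moment of $s_{n,e}$ equals that of $s_e$ for large $n$. Therefore
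\[
\limsup_ns_{n,e}(\{0\})\leq s_e(\{0\})\qquad\text{for all }e\in\mathcal{E}.
\]
L\"uck's theorem \cite{Luc94} says that the normalized kernel dimensions of a matrix over $\Z[\Gamma]$, along a chain of finite index normal subgroups with trivial intersection, converge to the von Neumann dimension of its $\ell^2$-kernel. Apply it to $M$, noting that $\R[H_n]$ is free over the group ring of the image of $\Gamma$. We get $\sum_es_{n,e}(\{0\})\to\sum_es_e(\{0\})$. Together with the inequalities above, this forces each summand to converge.
\end{proof}

\begin{rem}
After \eqref{eq-tame}, the proof uses only the graphs. It therefore applies to any tower of unramified harmonic covers of augmented metric graphs that are quotient maps by compatible finite group actions, with dilation factors equal to the orders of the edge stabilizers.
\end{rem}

\begin{thm}\label{thm-zero}
Assume that the residue characteristic is $0$. Then $\nu_{X_n}$ converges along every tower, and the limit depends only on $\varprojlim X_n$. For a cofinal tower the limit is $K_\Sigma/(2g-2)$, with $\Sigma$ the minimal skeleton.
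\end{thm}
\begin{proof}
All covers are tame, so Proposition \ref{prop-tame} gives convergence. Two towers with the same inverse limit have subsequences that can be interlaced into one tower, so their limits agree. For a cofinal tower, \eqref{eq-tame} reduces us to showing that all the groups $G_c$ are infinite. A vertex group contains a conjugate of the group of any adjacent edge, and it equals $G$ if there are no edges. So it is enough to treat an edge $e$.

Let $b$ be the first Betti number of $\Sigma$, and let $m\geq1$. Taking Kummer classes on the annuli defines a map $H^1(X,\mu_m)\to H_1(\Sigma,\Z/m)$. Its kernel is the group of $\mu_m$-torsors on the stable fibre, which has order $m^{2g-b}$. So the map is onto. If $e$ lies on a cycle, it follows that $|G_e|\geq m$ for every $m$. If $e$ is a bridge, then both sides of it have positive arithmetic genus. The stable fibre then has an \'etale double cover that is connected over each side. In the corresponding cover of $X$, the edges over $e$ lie on a cycle, and the previous case applies.
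\end{proof}

\section{The different in congruence towers}\label{sec-sen}
In this section, we prove Theorem \ref{thm-B}. We assume that the residue characteristic is $p$. We fix a $\Zp$-local system $\LL$ of rank $r$, with congruence tower $(X_n)$, and write $G_m=1+p^mM_r(\Zp)$.

\subsection{The geometric Sen operator}
Let $U$ be a connected smooth affinoid of dimension one over a complete algebraically closed field $C'\supset C$, with ring of functions $\cR$ and a toric coordinate $Z$. Put $\Pi=\pi_1(U)$, and let $\bR$ be the completed ring of functions on the universal pro-finite-\'etale cover. A superscript $+$ denotes power-bounded elements. For $h\in\cR^\times$, let $\kappa_h\colon\Pi\to\Zp$ be its Kummer character, and put $\kappa=\kappa_Z$.

The geometric Sen operator is a section $\theta$ of $\End(\LL)\otimes\widehat{\OO}\otimes\Omega^1$ on the pro-\'etale site. It is functorial in the local system and compatible with pullback; see \cite[\S3.1]{Pan22}, \cite[Theorem 1.0.3]{RC26} and \cite[Theorem 4.8]{Heu25}. It is defined by differentiating the Galois action on locally analytic vectors over the tower of $p$-power roots of $Z$. Explicitly, let the local system on $U$ be given by $\rho\colon\Pi\to\GL_r(\Zp)$. Suppose that $B\in\GL_r(\bR)$ and $\Theta\in M_r(\cR)$ satisfy
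\begin{equation}\label{eq-Sen}
\rho(\sigma)\,\sigma(B)=B\exp(\kappa(\sigma)\Theta)\qquad(\sigma\in\Pi),
\end{equation}
the exponential series being convergent. Then $\theta=B\Theta B^{-1}\,dZ/Z$. Such $B$ and $\Theta$ exist \'etale locally, so $\theta$ is also compatible with extension of the base field.

Now let $U$ be the unit circle, so that $\cR=C'\langle Z^{\pm1}\rangle$. We use two standard facts.
\begin{enumerate}[label=(\alph*)]
\item For $1\leq k\leq\infty$, the map $\cR^+/p^k\to H^1(\Pi,\bR^+/p^k)$, $f\mapsto f\kappa$, is injective, and its cokernel is killed by $p^2$. Here $p^\infty=0$. This follows from almost purity and \cite[Lemma 5.5]{Sch13a}.
\item For $h\in\cR^\times$, the classes of $\kappa_h$ and $(Zh'/h)\kappa$ agree after inverting $p$ \cite[Lemma 3.24]{Sch13b}. By (a), their difference in $H^1(\Pi,\bR^+)$ is killed by $p^2$.
\end{enumerate}

If $\rho$ takes values in $G_m$ and $n\leq2m$, then each $A\in M_r(\Zp)$ defines a character
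\[
\chi_{A,n}(\sigma):=\tr\big(A(\rho(\sigma)-1)\big)\bmod p^n .
\]
The next lemma relates it to $\theta$. Its proof uses Faltings' method of successive approximation \cite{Fal05}.

\begin{lem}\label{lem-Kummer}
Let $U$ be the unit circle and let $\rho(\Pi)\subset G_m$, where $6\leq m\leq n\leq2m-5$. If $\chi_{A,n}\equiv\kappa_h\bmod p^n$, then
\[
\tr(A\theta)\equiv\frac{dh}h\pmod{p^{n-2}\,\bR^+\,dZ/Z}.
\]
\end{lem}
\begin{proof}
We first solve \eqref{eq-Sen} with $B\equiv1$ and $\Theta\equiv0$ modulo $p^{m-2}$. Suppose that $B_j$ and $\Theta_j$ satisfy these two congruences, and that
\[
B_j^{-1}\rho(\sigma)\sigma(B_j)=\exp(\kappa(\sigma)\Theta_j)+p^jz(\sigma),\qquad z(\sigma)\in M_r(\bR^+),
\]
for some $j\geq m$. For $j=m$ we may take $B_m=1$ and $\Theta_m=0$. The left side and the exponential are both cocycles congruent to $1$ modulo $p^{m-2}$. So $z$ is an additive cocycle modulo $p^{m-2}$. By (a),
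\[
p^2z(\sigma)\equiv\kappa(\sigma)\Theta'-(\sigma-1)B'\pmod{p^{m-2}}
\]
for some $\Theta'\in M_r(\cR^+)$ and $B'\in M_r(\bR^+)$. Put $B_{j+1}=B_j(1+p^{j-2}B')$ and $\Theta_{j+1}=\Theta_j+p^{j-2}\Theta'$. The new error is divisible by $p^{j+m-5}$, hence by $p^{j+1}$. Passing to the limit gives $B$ and $\Theta$.

Modulo $p^{2m-5}$, equation \eqref{eq-Sen} reads $\rho(\sigma)-1\equiv\kappa(\sigma)\Theta-(\sigma-1)B$. Therefore $\chi_{A,n}$ and $\tr(A\Theta)\kappa$ have the same class in $H^1(\Pi,\bR^+/p^n)$. By (a) and (b), $\tr(A\Theta)\equiv Zh'/h$ modulo $p^{n-2}$. Finally, $B\Theta B^{-1}\equiv\Theta$ modulo $p^{2m-4}$.
\end{proof}

\subsection{Linearization on small discs}
Fix a point $x$ of type 2 with parameter $t$. Let $D=D_a$ be its generic disc, with coordinate $T=t-t(a)$. Choose a basis of $\LL_a$, and let $\rho$ be the monodromy representation based at $a$. Put
\[
G(u):=\rho\big(\pi_1(D(u),a)\big),\qquad\vartheta(A):=\tr(A\theta_a)/dt\in C' .
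\]
Thus $\vartheta\colon M_r(\Zp)\to C'$ is $\Zp$-linear, and $\Phi(x)=\int v(\vartheta(A))\,dA$.

A closed disc has trivial Picard group. So every character $\pi_1(D(u))\to\Z/p^k$ is the Kummer character of a unit $h$ with $h(a)=1$. Such a unit satisfies $v(h-1)>s$ on $D(u+s)$. By the binomial series, it is a $p^k$-th power on any closed disc where $v(h-1)>k+\frac1{p-1}$.

\begin{lem}\label{lem-split}
For large $n$, we have $G(7n/10)\subset G_{\lceil3n/5\rceil}$.
\end{lem}
\begin{proof}
The cover $X_{10}$ splits on some $D(u_0)$, so $G(u_0)\subset G_{10}$. For $m\geq10$, the group $G_m/G_{m+10}$ is abelian and killed by $p^{10}$. By the preceding paragraph, $G(u)\subset G_m$ therefore implies $G(u+11)\subset G_{m+10}$. Hence $G(u_0+11k)\subset G_{10+10k}$ for all $k\geq0$. This suffices, because $\frac{11}{10}\cdot\frac35<\frac7{10}$.
\end{proof}

\begin{prop}\label{prop-linear}
For all large $n$, all $u\geq19n/20$ and all $A\in M_r(\Zp)$, the character $\chi_{A,n}$ vanishes on $\pi_1(D(u))$ if and only if
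\[
v(\vartheta(A))+u>n+\frac1{p-1}.
\]
\end{prop}
\begin{proof}
Put $m=\lceil3n/5\rceil$ and $u_1=7n/10$, and take $n\geq30$ large enough for Lemma \ref{lem-split}. Then $\chi_{A,n}$ is a character of $\pi_1(D(u_1))$ with values in $p^m\Z/p^n$. So it is the Kummer character of $h=h_0^{p^m}$, for a unit $h_0$ on $D(u_1)$ with $h_0(a)=1$. On $D(u_1+1)$ we have $v(h_0-1)>1$, and hence
\[
h=\exp\Big(\sum_{k\geq1}b_kT^k\Big),\qquad v(b_k)+k(u_1+1)>m .
\]
For $k\geq2$ and $u\geq19n/20$, this gives
\[
v(b_k)+ku>m+2(u-u_1-1)\geq\tfrac{11}{10}n-2\geq n+1 .
\]
Thus $h\exp(-b_1T)$ is a $p^n$-th power on $D(u)$. It follows that $\chi_{A,n}$ vanishes there if and only if the series $\exp(b_1T/p^n)$ converges on $D(u)$. This happens exactly when $v(b_1)+u>n+\frac1{p-1}$.

Choose $\varpi\in C'$ of valuation $u_1$ and put $Z=1+T/\varpi$. The circle $\{v(Z)=0\}$ lies in $D(u_1)$ and contains $a$. At $a$ we have $dZ/Z=dt/\varpi$ and $dh/h=b_1\,dt$. Evaluating Lemma \ref{lem-Kummer} at the base point gives $v(\vartheta(A)-b_1)\geq n-2-u_1$. So $v(\vartheta(A)-b_1)+u>n+1$, and $b_1$ may be replaced by $\vartheta(A)$ in the criterion.
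\end{proof}

\subsection{Asymptotics of the different}

\begin{thm}\label{thm-different}
Assume $\theta\neq0$. For every point $x$ of type 2, the integral $\Phi(x)$ is finite, and
\[
\delta_{X_n}(x)=n+\frac1{p-1}-\Phi(x)+O(np^{-n/20}).
\]
\end{thm}
\begin{proof}
Let $I_n(u)$ be the image of $G(u)$ in $\GL_r(\Z/p^n)$. By Proposition \ref{prop-generic} and Lemma \ref{lem-disc},
\begin{equation}\label{eq-integral}
\delta_{X_n}(x)=\int_0^\infty\Big(1-\frac1{|I_n(u)|}\Big)du .
\end{equation}
Put $n'=n+\frac1{p-1}$ and $q_n(u)=\vol\{A:v(\vartheta(A))>n'-u\}$. Let $n$ be large and $u\geq19n/20$. The map $\gamma\mapsto\gamma-1$ embeds $I_n(u)$ in the additive group $M_r(\Z/p^n)$. So $A\mapsto\chi_{A,n}$ is a surjective homomorphism onto the character group of $I_n(u)$, and its kernel has volume $1/|I_n(u)|$. Proposition \ref{prop-linear} now gives
\begin{equation}\label{eq-prob}
1/|I_n(u)|=q_n(u)\qquad(u\geq19n/20).
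\end{equation}

Suppose first that $\vartheta\neq0$, and let $v_0=v(\vartheta(A_0))$ be the minimum of $v\circ\vartheta$. Modulo the subgroup $\{A:v(\vartheta(A))>s\}$, the element $A_0$ has order at least $p^{s-v_0}$. That subgroup therefore has volume at most $p^{v_0-s}$. In particular, $\Phi(x)$ is finite. Both sides of \eqref{eq-prob} are nondecreasing functions of $u>0$. So for $u\leq19n/20$, both lie between $0$ and $q_n(19n/20)\leq p^{v_0-n/20}$. By \eqref{eq-integral} and Fubini's theorem,
\begin{align*}
\delta_{X_n}(x)&=\int_0^\infty(1-q_n(u))\,du+O(np^{-n/20})\\
&=\int\max\big(0,n'-v(\vartheta(A))\big)\,dA+O(np^{-n/20}).
\end{align*}
By the same volume bound, the last integral is $n'-\Phi(x)+O(p^{-n})$.

It remains to show that $\vartheta\neq0$ for every $x$. On some affinoid perfectoid in the pro-\'etale site of $X$, a matrix entry of $\theta$ is nonzero, hence invertible on a nonempty rational subset. Pro-\'etale maps are open, so the image of this subset contains an affinoid domain of $X$, and thus a point $x_0$ of type 2. By the case already treated, $\delta_{X_n}(x_0)=n+O(1)$. If $\vartheta$ vanished for some $x$, then \eqref{eq-integral} and \eqref{eq-prob} would give $\delta_{X_n}(x)\leq19n/20$ for large $n$. This contradicts Corollary \ref{cor-Harnack}.
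\end{proof}

\begin{thm}\label{thm-senzero}
If $\theta=0$, then $X_n\to X_{15}$ is tame for all $n\geq15$.
\end{thm}
\begin{proof}
Fix $x$ of type 2. Compatible lifts of $a$ give generic discs $D_n$ in the curves $X_n$. Put $\beta_n=\beta(D_{n+1}/D_n)$. By Lemma \ref{lem-disc}(ii), it suffices to show that $\beta_n=0$ for $n\geq15$. We first claim that, for such $n$,
\begin{equation}\label{eq-small}
\beta_n\leq\beta(D_{n+2}/D_n)\leq4p^{11-n}<\tfrac12 .
\end{equation}
Let $T$ be the coordinate on $D_n$, and take $\varpi$ of small valuation $\epsilon>0$. On $D_n(\epsilon)$ the monodromy lies in $G_n$. So $\chi_{A,2n-5}/p^n$ is a character modulo $p^{n-5}$. It is the Kummer character of a unit $h_0=1+\sum_{k\geq1}c_k(T/\varpi)^k$, with $v(c_k)>0$. Apply Lemma \ref{lem-Kummer} to $h=h_0^{p^n}$ and $Z=1+T/\varpi$. Since $\theta=0$, it gives $v(kc_k)\geq n-7$ for all $k$. In particular, $v(c_k)\geq4$ for $k\leq p^{n-11}$. Hence $v(h_0-1)\geq4$ on $D_n(\epsilon+4p^{11-n})$, and $h_0$ is a $p^2$-th power there. This holds for all $A$, so the monodromy on that disc lies in $G_{n+2}$. Letting $\epsilon\to0$ proves \eqref{eq-small}.

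Now suppose that $\beta_n>0$ for some $n\geq15$. By Lemma \ref{lem-disc}(i), the cover $X_{n+1}\to X_n$ does not split on $D_n(\beta_n)$. Choose $A$ such that the character $\psi=\chi_{A,n+2}/p^n\colon\pi_1(X_n)\to\Z/p^2$ is nonzero modulo $p$ on this disc. The covers of $X_n$ defined by $\psi$ and by $\psi\bmod p$ have generic discs $E\to E'\to D_n$, with $\beta(E'/D_n)=\beta_n$. By \eqref{eq-small}, Lemma \ref{lem-Hyodo} applies, so $\psi$ is nontrivial on $D_n(2\beta_n)$. By Lemma \ref{lem-disc}, $D_{n+1}(2\beta_n-d)$ maps isomorphically onto that disc, where $d=d(D_{n+1}/D_n)\leq\beta_n$. Hence $\beta_{n+1}\geq2\beta_n-d\geq\beta_n$. By induction, $\beta_k\geq\beta_n$ for all $k\geq n$, which contradicts \eqref{eq-small}.
\end{proof}

\section{Limits of canonical measures}\label{sec-limits}
In this section, we prove Theorems \ref{thm-C} and \ref{thm-D} and finish the proof of Theorem \ref{thm-A}. Except in Theorem \ref{thm-functorial}, the residue characteristic is $p$.

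\subsection{Congruence towers}

\begin{thm}\label{thm-congruence}
Let $\ell$ be any prime, and let $(X_n)$ be the congruence tower of a $\Z_\ell$-local system $\LL$. Then $\nu_{X_n}$ converges to a probability measure $\nu_\LL$. If $\ell=p$ and $\theta\neq0$, then for every test function $f$ carried by $\Sigma$,
\begin{equation}\label{eq-limit}
(2g-2)\int f\,d\nu_\LL=\int f\,dK_\Sigma-\int\Phi\,\Delta f,
\end{equation}
and $\int f\,d\nu_{X_n}=\int f\,d\nu_\LL+O(np^{-n/20})$.
\end{thm}
\begin{proof}
If $\ell\neq p$, then $X_n\to X_1$ has $\ell$-power degree and is tame. If $\ell=p$ and $\theta=0$, then $X_n\to X_{15}$ is tame by Theorem \ref{thm-senzero}. In both cases Proposition \ref{prop-tame} applies.

In the remaining case, insert Theorem \ref{thm-different} into Corollary \ref{cor-wild}. The measure $\Delta f$ is supported on finitely many points of type 2 and has total mass $0$. So the constant $n+\frac1{p-1}$ contributes nothing, and $\int f\,d\nu_{X_n}$ converges to the stated value at the stated rate. Since test functions are dense, the probability measures $\nu_{X_n}$ converge.
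\end{proof}

For $\xi\in H^1(X,\Zp)$, the Hodge--Tate form $\omega_\xi$ is the image of $\xi$ under the second map in the exact sequence \cite[\S3]{Sch13b}
\begin{equation}\label{eq-HT}
0\to H^1(X,\OO_X)\to H^1(X,\Zp)\otimes C\to H^0(X,\Omega^1_X)\to0 .
\end{equation}

\begin{cor}\label{cor-abelian}
Let $\xi_1,\dots,\xi_k\in H^1(X,\Zp)$, and assume that not all $\omega_{\xi_i}$ vanish. Let $X_n$ be the smallest cover on which all $\xi_i$ vanish modulo $p^n$. Then
\[
\nu_{X_n}\longrightarrow\frac1{2g-2}\int_{\Zp^k}\dv\Big(\sum_ic_i\omega_{\xi_i}\Big)\,dc .
\]
In particular, for $k=1$ the limit is $\dv(\omega_{\xi_1})/(2g-2)$.
\end{cor}
\begin{proof}
On a toric chart, write $\omega_\xi=w\,dZ/Z$. By definition, $\xi(\sigma)=w\kappa(\sigma)-(\sigma-1)b$ for some $b\in\bR$. So \eqref{eq-Sen} holds for
\[
\rho=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad\Theta=\begin{pmatrix}0&w\\0&0\end{pmatrix}.
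\]
Let $\LL$ be the direct sum of these local systems for $\xi_1,\dots,\xi_k$. Its congruence tower is $(X_n)$. Moreover $\tr(A\theta)=\omega_c:=\sum c_i\omega_{\xi_i}$, where $c_1,\dots,c_k$ are $k$ distinct entries of $A$. Hence $\Phi(x)=\int v_x(\omega_c)\,dc$, and $\omega_c\neq0$ for almost all $c$. By \eqref{eq-slope},
\[
\int f\,dK_\Sigma-\int v(\omega_c)\,\Delta f=\int f\,d\big(\dv\omega_c\big).
\]
Integrate over $c$ and compare with \eqref{eq-limit}.
\end{proof}

Taking a basis of $H^1(X,\Zp)$ gives the last assertion of Theorem \ref{thm-C}.

\subsection{Cofinal towers}
The group $\pi_1(X)$ is topologically finitely generated, so $X$ has only countably many covers. The space $X$ need not be metrizable, and we need the following lemma for a diagonal argument.

\begin{lem}\label{lem-metric}
The closure of the set of all $\nu_Y$ is compact and metrizable.
\end{lem}
\begin{proof}
Choose skeleta $\Sigma_1\subset\Sigma_2\subset\cdots$ whose union $W_0$ contains the support of every $\nu_Y$, and let $W$ be the closure of $W_0$. Let $f$ be a test function carried by $\Sigma$. On $W_0$, and hence on $W$, we have
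\[
|f-f\circ\tau_{\Sigma_j}|\leq\sup|f'|\cdot\operatorname{length}\big((\Sigma\cap W_0)\smallsetminus\Sigma_j\big),
\]
and the right side tends to $0$. So the continuous functions that factor through some $\tau_{\Sigma_j}$ are dense among all continuous functions on $W$. This function space is therefore separable, and the probability measures on $W$ form a compact metrizable space.
\end{proof}

Let $\cL(X)$ be the set of limits of $\nu_{X_n}$ along those cofinal towers for which the limit exists.

\begin{thm}\label{thm-cofinal}
The set $\cL(X)$ has the following properties.
\begin{enumerate}
\item It contains $\nu_\LL$ for every $\Zp$-local system $\LL$ with $\theta\neq0$. In particular, it contains $\dv(\omega_\xi)/(2g-2)$ whenever $\omega_\xi\neq0$.
\item There are uncountably many measures of the latter form.
\item There is a cofinal tower along which $\nu_{X_n}$ accumulates at every point of $\cL(X)$. Along this tower, $\nu_{X_n}$ diverges.
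\end{enumerate}
\end{thm}
\begin{proof}
Enumerate the covers as $Y_1,Y_2,\dots$, and fix a metric as in Lemma \ref{lem-metric}. Call a measure $\nu$ \emph{attainable} if every cover $Y$ is dominated by covers $Y'$ with $\nu_{Y'}$ arbitrarily close to $\nu$. Every element of $\cL(X)$ is attainable. Given attainable measures $\nu_1,\nu_2,\dots$, we can choose $X_n$ inductively so that it dominates $X_{n-1}$ and $Y_n$, and so that $\nu_{X_n}$ is within $1/n$ of $\nu_n$. The resulting tower is cofinal. Constant sequences show that attainable measures lie in $\cL(X)$. A sequence that visits each point of a countable dense subset of $\cL(X)$ infinitely often gives the tower in (iii). Its divergence will follow from (ii).

For (i), let $\pi\colon Y\to X$ be a cover and put $\LL'=\LL\oplus\pi_*\Zp$. Every term of the congruence tower of $\LL'$ dominates $Y$. The second summand becomes trivial on $Y$, so the Sen operator of $\LL'$ is $\theta\oplus0$. Hence $\LL'$ and $\LL$ have the same function $\Phi$, and $\nu_{\LL'}=\nu_\LL$ by \eqref{eq-limit}. Thus $\nu_\LL$ is attainable. The second assertion follows from Corollary \ref{cor-abelian}.

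For (ii), since $g\geq2$, the sequence \eqref{eq-HT} provides classes $\xi_1,\xi_2$ whose forms are linearly independent over $C$. The forms $\omega_{\xi_1+c\xi_2}$ with $c\in\Zp$ are pairwise non-proportional, so their divisors are distinct.
\end{proof}

\begin{rem}
The same construction can be carried out inside the $\Zp^2$-cover defined by $\xi_1$ and $\xi_2$, alternating between the divisors of their two forms. So divergence already occurs for a tower with group $\Zp^2$.
\end{rem}

We have not determined all of $\cL(X)$.

\begin{quest}
For a curve over $\mathbb{C}_p$, does $\cL(X)$ contain every probability measure on $X$?
\end{quest}

\subsection{Functorial measures}

\begin{thm}\label{thm-functorial}
The following are equivalent.
\begin{enumerate}
\item The residue characteristic of $C$ is $0$.
\item There are probability measures $m_X$ on all curves $X/C$ of genus $\geq2$ such that $\pi_*m_Y=m_X$ for every finite \'etale $C$-morphism $\pi\colon Y\to X$.
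\end{enumerate}
\end{thm}
\begin{proof}
Assume (i), and let $m_X$ be the limit along cofinal towers given by Theorem \ref{thm-zero}. A cofinal tower over $X$ is eventually a cofinal tower over $Y$, so (ii) holds.

Now assume that (ii) holds in residue characteristic $p$. Choose a quaternion division algebra over $\Q$ that is split at $p$ and at $\infty$, and a neat level away from $p$. For a compact open subgroup $K\subset\GL_2(\Q_p)$, let $S_K$ be the corresponding Shimura curve over $C$. It is a finite disjoint union of curves $S_{K,i}$ of genera $g_i\geq2$. Give $S_K$ the probability measure proportional to $\sum_i(g_i-1)m_{S_{K,i}}$. By (ii) and the Riemann--Hurwitz formula, these measures are compatible with the transition maps, which are finite \'etale of constant degree. They are also compatible with the isomorphisms $S_K\cong S_{\gamma^{-1}K\gamma}$ for $\gamma\in\GL_2(\Q_p)$. They therefore define a $\GL_2(\Q_p)$-invariant probability measure on the compact space $\varprojlim_KS_K$.

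The Shimura datum is of Hodge type. By \cite[Theorem 2.1.3]{CS17}, the perfectoid Shimura curve has a $\GL_2(\Q_p)$-equivariant Hodge--Tate period map to the projective line. Passing to Berkovich spaces gives a continuous equivariant map $\varprojlim_KS_K\to\mathbb{P}^1$. We obtain an invariant probability measure on the Berkovich line $\mathbb{P}^1$.

No such measure exists. Indeed, the map $z\mapsto pz$ shifts $v(z)$ by $1$. The disjoint sets $\{k\leq v(z)<k+1\}$, $k\in\Z$, would thus have equal mass, and hence mass $0$. So the measure would be supported on $\{0,\infty\}$. By invariance it would also be supported on $\{1,-1\}$, which is absurd.
\end{proof}

\end{document}
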